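\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amsfonts, amsthm, amssymb}

\title{On Zhu's algebra and $C_2$--algebra of vertex operator algebras with finitely many conformal weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Specm}{Specm}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathcal G}
\newcommand{\J}{\mathcal J}
\newcommand{\F}{\mathcal F}
\newcommand{\one}{\mathbf 1}

\begin{document}
\maketitle

\begin{abstract}
We show that Zhu's algebra detects the quasi-lisse property. Let $V$ be a simple, strongly finitely generated vertex operator algebra of CFT type. We prove that the spectrum of the $C_2$--algebra $\mathcal P(V)$ has finitely many symplectic leaves if and only if the conformal vector is algebraic in $A(V)$. Equivalently, the irreducible admissible $V$-modules have only finitely many lowest conformal weights. In this case the spectrum is irreducible and its normalization has symplectic singularities. In the remaining case, all but finitely many complex numbers are lowest conformal weights.
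\end{abstract}
\tableofcontents

\section{Introduction}

Y. Zhu \cite{Zhu} attached two algebras to a vertex operator algebra $V$. The associative algebra $A(V)$ classifies the irreducible admissible $V$-modules. The Poisson algebra $\mathcal P(V)=V/C_2(V)$ controls the finiteness properties of $V$. There is an epimorphism
\begin{equation}\label{epi}
\mathcal P(V)\to \gr A(V),
\end{equation}
so information passes easily from $\mathcal P(V)$ to $A(V)$. The opposite direction is harder, since \eqref{epi} can have a kernel, as M. Gaberdiel and T. Gannon discuss in \cite{GG}. For the symplectic fermions $SF(d)^+$, D. Adamovi\'c and A. \v Ceperi\'c \cite{AC} proved that there is no kernel. They also computed the center of $A(SF(d)^+)$ and the minimal polynomial of $[\omega]$.

Following T. Arakawa and K. Kawasetsu \cite{AK}, $V$ is called quasi-lisse if the associated variety $X_V=\Specm\mathcal P(V)$ has finitely many symplectic leaves. This class contains the $C_2$-cofinite VOAs and the admissible affine VOAs. It is expected to contain all VOAs coming from four-dimensional superconformal field theories \cite{BR}. A quasi-lisse VOA has finitely many irreducible ordinary modules, and their characters satisfy modular linear differential equations \cite{AK}. T. Arakawa and A. Moreau \cite[Conjecture 1]{AM} conjectured that $X_V$ is irreducible if $V$ is also simple.

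The closest earlier result in the direction from $A(V)$ to $\mathcal P(V)$ is due to C. Dong, X. Gao, L. Ren and Y. Zhu \cite{DGRZ}. For a simple, strongly finitely generated $V$ of CFT type they proved:
\begin{itemize}
\item $\mathcal P(V)$ is finite-dimensional if and only if $A(V)$ is;
\item if $[\omega]$ is algebraic in $A(V)$, then the kernel of \eqref{epi} is nilpotent, and the Euler vector field is tangent to every symplectic leaf of $X_V$.
\end{itemize}
The second statement leaves open whether the number of leaves is finite. We prove that it is. This gives a description of the quasi-lisse property in terms of representation theory.

\begin{thm}\label{main}
Let $V$ be a simple, strongly finitely generated VOA of CFT type. The following are equivalent:
\begin{enumerate}
\item $V$ is quasi-lisse;
\item the irreducible admissible $V$-modules have only finitely many lowest conformal weights;
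\item $[\omega]$ is algebraic in $A(V)$;
\item the center of $A(V)$ is finite-dimensional.
\end{enumerate}
If these conditions hold, then $X_V$ is irreducible and its normalization has symplectic singularities. If they fail, then all but finitely many complex numbers are lowest conformal weights of irreducible admissible $V$-modules.
\end{thm}

The substance of the theorem is the implication $(3)\Rightarrow(1)$. It is the quasi-lisse counterpart of the statement that rationality implies $C_2$-cofiniteness. The irreducibility assertion is the conjecture of Arakawa and Moreau, with no assumption of self-duality. We deduce Theorem \ref{main} from \cite{DGRZ} and from the following result, whose proof is independent of \cite{DGRZ}.

\begin{thm}\label{geom}
Let $V$ be a simple, self-dual, strongly finitely generated VOA, graded by $\frac12\Z_{\ge0}$, with $V_0=\C\one$. Assume that the Euler vector field is tangent to every symplectic leaf of $X_V$. Then $V$ is quasi-lisse, $X_V$ is irreducible, and the normalization of $X_V$ has symplectic singularities.
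\end{thm}

The proof compares two estimates for the dimension of a family of polynomial curves through a general point of an irreducible component $X_1$ of $X_V$. It has three steps:
\begin{enumerate}
\item We find a relation for a power of $\omega$ which is much stronger than nilpotency in $\mathcal P(V)$. It prevents the Liouville form on the leaves from having poles.
\item Using the invariant bilinear form, we produce a family of dimension at least $\dim X_1$. By step 1, all its curves are tangent to the leaves.
\item Using step 1 again, we show that such a family has dimension at most the generic rank $2n$ of the Poisson bracket on $X_1$.
\end{enumerate}
Hence $\dim X_1\le 2n$, so $X_1$ contains an open leaf. The rest follows from refinements of the same arguments.

Several ideas come from elsewhere. The filtrations are variants of H. Li's filtration \cite{Li05}. Step 1 adapts H. Levi's proof of Ritt's low power theorem \cite{Levi}. It uses a chiral form of the formal Darboux--Weinstein decomposition (cf.\ \cite{Kal}), in the spirit of the free field realizations of \cite{BMR}. Points of $X_V$ are used as generalized vacua, as in \cite{DGRZ}. Step 3 is the usual count of deformations of a free rational curve \cite{Kol}.

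\subsection*{Future work}
We do not know whether the nilpotency of $\overline\omega$ in $\mathcal P(V)$ can be added to the conditions of Theorem \ref{main}. We also do not know whether $X_V$ is irreducible, or even equidimensional, for simple VOAs which are not quasi-lisse.

\section{Main definitions}

\subsection{The associated variety}
We write $Y(a,z)=\sum_n a_nz^{-n-1}$, $L(n)=\omega_{n+1}$ and $\partial=L(-1)$. We call $V$ \emph{conical} if $V=\bigoplus_{\Delta\in\frac12\Z_{\ge0}}V_\Delta$, $V_0=\C\one$, and $V$ is strongly generated by finitely many homogeneous vectors $a^1,\dots,a^m$, of weights $\Delta_i>0$. In Theorem \ref{main} the weights are integers. We use Zhu's algebra only in that case.

Put $R=\mathcal P(V)$ and $X=X_V\subset\C^m$. We regard a point $p\in X$ as a linear function on $V$. It satisfies $p(a_{-1}b)=p(a)p(b)$ and $p(C_2(V))=0$. The operator $L(0)$ induces the Euler derivation $E$ of $R$. We let $s\in\C$ act on $X$ by multiplying the $i$-th coordinate by $s^{2\Delta_i}$, and we put $H_f=\{f,\cdot\}$. The tangency assumption of Theorem \ref{geom} reads:
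\begin{equation}\tag{E}\label{E}
\text{for each } p\in X \text{ there is } b\in V \text{ with } p(L(0)a)=p(b_0a)\text{ for all }a\in V.
\end{equation}
Take $a=\omega$. Since $b_0\omega\in\partial V$, we get $p(\omega)=0$. So \eqref{E} implies that $\overline\omega$ is nilpotent.

Let $Z\subset X$ be an irreducible closed Poisson subvariety. Let $Z^\circ$ be the set of its smooth points at which the bracket has maximal rank. The fields $H_f$ define a foliation $\F$ on $Z^\circ$, with the symplectic form $\Omega(H_f,H_g)=\{f,g\}$ on its leaves. Under \eqref{E}, $Z$ is a cone and $E$ is tangent to $\F$. We can then define the \emph{Liouville form} $\theta$ on the leaves by $\theta(H_f)=Ef$. The bracket has weight $-1$, so
\begin{equation}\label{liouville}
d\theta=\Omega,\qquad s^*\Omega=s^2\Omega .
\end{equation}
A normal variety has \emph{symplectic singularities} if its smooth locus carries a symplectic form which extends to a regular form on a resolution \cite{Be}.

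\subsection{Invariant bilinear forms}
A conical $V$ is \emph{self-dual} if it has a nondegenerate bilinear form, for which different weight spaces are orthogonal, such that
\begin{equation}\label{inv}
(a_nu,v)=e^{\pi i\Delta}\sum_{j\ge0}\frac1{j!}\,\bigl(u,(L(1)^ja)_{2\Delta-n-j-2}\,v\bigr),\qquad a\in V_\Delta .
\end{equation}
A simple conical $V$ with $L(1)V_1=0$ is self-dual \cite{Li94}. Indeed, the projection $\varepsilon:V\to V_0=\C$ is then a vacuum-like vector in the contragredient module. This argument applies also to half-integral weights.

We need the following result. The vector $e$ is constructed in the proof of \cite[Theorem 1]{DGRZ}; see Sections 1, 4 and 7 there.

\begin{thm}[\cite{DGRZ}]\label{dgrz}
Let $V$ be as in Theorem \ref{main}, and let $[\omega]$ be algebraic in $A(V)$. Then the kernel of \eqref{epi} is nilpotent. Moreover, for every $p\in X$ there is $b\in V$ such that $e=\omega+\partial b$ satisfies $p(e_jV)=0$ for $-1\le j\le2$.
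\end{thm}

The case $j=1$ is \eqref{E}. We use the case $j=2$ only to shift the conformal vector, in the sense of \cite{DM}.

\begin{lem}\label{shift}
Under the assumptions of Theorem \ref{dgrz}, there is $h\in V_1$ such that $V$, with the conformal vector $\omega'=\omega+\partial h$, is conical, self-dual and satisfies \eqref{E}.
\end{lem}
\begin{proof}
Apply Theorem \ref{dgrz} to $p=\varepsilon$, and let $h$ be the component of $b$ in $V_1$. Then $\omega'$ is a Virasoro vector with $L'(-1)=\partial$, $L'(0)=L(0)-h_0$ and $L'(1)=L(1)-2h_1$. All three operators are annihilated by $\varepsilon$.

The series $\varepsilon(Y(u,z)v)$ is a Laurent polynomial. Let $B(u,v)$ be its value at $z=1$. Suppose that $B(u,V)=0$. Replacing $v$ by $\partial^kv$, we see that this polynomial vanishes for every $v$. By skew-symmetry, $\varepsilon$ then vanishes on the ideal generated by $u$. So $u=0$.

Commuting $L'(0)$ and $L'(1)$ with $Y(u,z)$ gives
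$$B\bigl((L'(0)+L'(1))u,v\bigr)=B\bigl(u,(L'(0)-L'(1))v\bigr).$$
Hence $L'(0)$ is self-adjoint for the form $P(u,v)=B(e^{L'(1)}u,e^{-L'(1)}v)$. The derivation $h_0$ commutes with $L'(1)$, so it is skew-adjoint for $P$. The nilpotent part of $h_0$ is therefore both self-adjoint and skew-adjoint, and so it vanishes.

Let $u\in V_\Delta$ be an eigenvector of $h_0$ with eigenvalue $\mu$. Its new weight is $\Delta'=\Delta-\mu$. It pairs nontrivially with a vector of new weight $\Delta'$ and $h_0$-eigenvalue $-\mu$. That vector has old weight $\Delta'-\mu\in\Z_{\ge0}$. So $2\Delta'$ is an integer and $2\Delta'\ge\Delta$. This shows that the new grading is conical. Since $\varepsilon L'(1)=0$, the algebra is self-dual. Condition \eqref{E} persists because $L'(0)=L(0)-h_0$.
\end{proof}

\subsection{Filtrations}\label{filt}
Let $x^1,\dots,x^l$ be strong generators of $V$, each a homogeneous vector plus a multiple of $\one$. We view a monomial $x^{i_1}_{-1-n_1}\cdots x^{i_s}_{-1-n_s}\one$, with $n_j\ge0$, as a product of \emph{letters} $\partial^{n_j}x^{i_j}$. We say that it has $\sum n_j$ \emph{derivatives}.

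Give the $x^i$ nonnegative degrees in $\Z$, or in $\Z^2$ with the product order. Give $\partial$ a degree $\delta$, and fix $0<\eta\le\delta$. Let $V^\mu$ be the span of the monomials of degree $\ge\mu$. Assume that for $n\ge0$ each $x^i_nx^j$ is a combination of monomials of degree at least $\deg x^i+\deg x^j-(n+1)\delta+\eta$, whose weights are less than the sum of the weights of $x^i$ and $x^j$. The commutator and associativity formulas, with the usual induction on weight (cf.\ \cite{Li05}), give $\partial V^\mu\subset V^{\mu+\delta}$ and
\begin{equation}\label{mult}
(V^\mu)_nV^\nu\subset
\begin{cases}V^{\mu+\nu-(n+1)\delta},&n<0,\\ V^{\mu+\nu-(n+1)\delta+\eta},&n\ge0.\end{cases}
\end{equation}
So the $(-1)$-st product is commutative and associative up to terms whose degree is higher by $\eta$. Also, the letters in a spanning set of $V^\mu$ can be put in any prescribed order.

Our main example has the generators $a^i$ of degree $(0,0)$, the extra generator $\omega$ of degree $(0,1)$, and $\delta=\eta=(1,1)$. The assumption holds because $\omega_0=\partial$, $a_0\omega\in\partial V$ and $\omega_1\omega=2\omega$. We denote this filtration by $G^{k,p}$. It is spanned by the monomials with at least $k$ derivatives, in which the number of derivatives plus the number of letters $\partial^j\omega$ is at least $p$. Li's filtration is $F^k=G^{k,0}=G^{k,k}$, and $F^1=C_2(V)$.

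Put $G^p=G^{0,p}$ and
$$\G=\bigoplus_{p\ge0}G^p/G^{p+1}.$$
This is a commutative differential algebra. It is generated by $\G_0=R/(\overline\omega)$, the class $t\in\G_1$ of $\omega$, and their derivatives. For $a\in V$ and $k\ge0$, the mode $a_k$ induces a derivation of $\G$ of degree $-k$, with $[\partial,a_k]=-ka_{k-1}$. By skew-symmetry,
\begin{equation}\label{modes}
a_0f=\{a,f\}\quad(f\in\G_0),\qquad a_0t=\partial(Ea)-\partial a,\qquad a_1t=Ea .
\end{equation}
Let $\J\subset\G$ be the ideal generated by $\partial\G$.

\section{A relation for the conformal vector}

In this section $V$ is conical and satisfies \eqref{E}. It need not be simple.

\begin{lem}[Technical Lemma]\label{tech}
We have $t^N\in\J$ for some $N$. In other words,
\begin{equation}\label{rel}
t^N=\sum_\mu f_\mu\,\mu,\qquad f_\mu\in\G_0,
\end{equation}
where each $\mu$ is a monomial in $t$ and in derivatives of $t,a^1,\dots,a^m$, having $i<N$ letters $\partial^jt$ $(j\ge0)$ and $N-i$ derivatives.
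\end{lem}

The proof is in subsection \ref{subsec:tl}. We first describe $V$ near a point of $X$ and draw the conclusions that we need later.

\subsection{Completion at a point}\label{subsec:darboux}
Fix $r\in X$. Apply subsection \ref{filt} to the generators $x^i=a^i-r(a^i)\one$, all of degree $1$, with $\delta=3$ and $\eta=1$. The condition on degrees is empty. We get subspaces $N^j$ of finite codimension, with $N^1=\ker r$ and $F^k\subset N^{3k}$.

Put $\widehat V=\varprojlim V/N^j$, and denote closures in $\widehat V$ by a hat. All products extend continuously to $\widehat V$. The Borcherds identity holds there, with convergent sums. The quotient $\widehat R=\widehat V/\widehat F^1$ is the completion of $R$ at $r$. The space $\widehat V$ is linearly compact, so finite sums and continuous images of closed subspaces are closed.

Let $2n$ be the rank of the Poisson bracket at $r$.

\begin{prop}\label{darboux}
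There are $y^1,\dots,y^{2n}\in\widehat N^1$, and a second basis $\tilde y^\alpha$ of their span, such that $y^\alpha_k\tilde y^\beta=\delta_{k,0}\delta_{\alpha,\beta}\one$ for $k\ge0$. Let
$$W=\{w\in\widehat V: y^\alpha_kw=0\text{ for all }\alpha\text{ and }k\ge0\}.$$
Every $v\in\widehat V$ has a unique convergent expansion $v=\sum_\nu\xi^\nu w_\nu$. Here $w_\nu\in W$, and $\xi^\nu$ runs over the monomials in the operators $\tilde y^\alpha_{-1-k}$, $k\ge0$.

If $\xi^\nu$ has $|\nu|$ derivatives, then $v\in\widehat G^{k,p}$ if and only if $w_\nu\in\widehat G^{k-|\nu|,p-|\nu|}$ for all $\nu$. The constant term $c:\widehat V\to W$ commutes with $\partial$ and with the modes of $W$.
\end{prop}
\begin{proof}
Start with linear combinations $y^\alpha$ of the $x^i$ for which the matrix $J^{\alpha\beta}=r(y^\alpha_0y^\beta)$ is invertible. Write
$$\sum_{k\ge0}\frac{\lambda^k}{k!}\,y^\alpha_ky^\beta=J^{\alpha\beta}\one+\epsilon^{\alpha\beta}(\lambda),$$
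and give $\lambda$ degree $3$. Suppose that $\epsilon$ has total degree at least $s\ge1$, as it does initially with $s=1$. We correct the $y^\alpha$ so that $s$ increases.

The algebra $\mathcal A=\gr_NV$ is a Poisson vertex algebra, with a $\lambda$-bracket of degree $-2$. In it $\{y^\alpha{}_\lambda\,y^\beta\}=J^{\alpha\beta}$. Let $\tilde y^\alpha$ be the dual basis. The operators $y^\alpha_k$ are commuting, locally nilpotent derivations of $\mathcal A$, and $y^\alpha_k(\partial^l\tilde y^\beta)=k!\,\delta_{k,l}\delta_{\alpha,\beta}$. Hence $\mathcal A=\mathcal A_0[\partial^k\tilde y^\alpha]$ is a polynomial ring over their common kernel $\mathcal A_0$.

By skew-symmetry and the Jacobi identity, the degree $s$ part of $\epsilon$ is a $2$-cocycle of the abelian Lie conformal algebra on the $y^\alpha$, with values in $\mathcal A$. The complex computing this cohomology is the de Rham complex of $\mathcal A$ over $\mathcal A_0$, taken modulo the image of $\partial$ (see \cite{BKV}, \cite{DK}). Under this identification $\lambda^k$ corresponds to $d(\partial^k\tilde y^\alpha)$.

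Contraction with the Euler field in the variables $\partial^k\tilde y^\alpha$ commutes with $\partial$. By Cartan's formula, the complex is therefore exact in positive degrees. So there are $u^\alpha\in\mathcal A$ of degree $s+1$ such that $\{y^\alpha{}_\lambda\,u^\beta\}+\{u^\alpha{}_\lambda\,y^\beta\}$ cancels the degree $s$ part of $\epsilon^{\alpha\beta}$. Add lifts of the $u^\alpha$ to the $y^\alpha$. The new error has degree at least $s+1$, and the process converges.

For the limit, the operators $\tilde y^\alpha_{-1-k}$ and $y^\alpha_k$ satisfy the canonical commutation relations. Let $d^\nu$ be the monomial in the $y^\alpha_k$ which corresponds to $\xi^\nu$. Then
$$c=\sum_\nu\frac{(-\xi)^\nu d^\nu}{\nu!},\qquad w_\nu=\frac{c(d^\nu v)}{\nu!}$$
give the expansion, by Taylor's formula. The sums converge because $\xi^\nu\widehat V$ tends to $0$. The statement about $\widehat G^{k,p}$ follows from \eqref{mult}. Finally, $W$ is a closed subalgebra whose modes commute with those of the $y^\alpha$, and $\partial$ preserves the span of the nonconstant terms.
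\end{proof}

In particular $\widehat R=R_W[[\tilde y]]$, where $R_W$ is the image of $W$. Let $\mathfrak m_W$ be the maximal ideal of $R_W$. Since the rank at $r$ is $2n$, we have $\{\mathfrak m_W,\mathfrak m_W\}\subset\mathfrak m_W$. So $\mathfrak m_W[[\tilde y]]$ is a Poisson ideal. It is the ideal of the formal symplectic leaf through $r$.

Put $W^{k,p}=W\cap\widehat G^{k,p}$ and $\G_W=\bigoplus_pW^{0,p}/W^{0,p+1}$. Let $\J_W\subset\G_W$ be the ideal generated by $\partial\G_W$.

\subsection{Arcs tangent to the leaves}
Let $Z\subset X$ be an irreducible closed Poisson subvariety.

\begin{lem}\label{leaf}
Let $\gamma(x)$ be a holomorphic arc in $Z^\circ$ tangent to $\F$. Then
\begin{equation}\label{arc}
f\mapsto f\circ\gamma\quad(f\in\G_0),\qquad t\mapsto\theta(\gamma')
\end{equation}
defines a homomorphism of differential algebras from $\G$ to the holomorphic functions of $x$.
\end{lem}
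\begin{proof}
Apply Proposition \ref{darboux} at $r=\gamma(0)$. It identifies $\bigoplus_p\widehat G^p/\widehat G^{p+1}$ with $\G_W[[\tilde y]][\partial^k\tilde y:k\ge1]$. Send to zero the maximal ideal of the degree zero part of $\G_W$, and all its parts of positive degree. We get a differential homomorphism $\G\to\C[[\tilde y]][\partial^k\tilde y:k\ge1]$. On $\G_0$ it is the restriction to the formal leaf.

The image of $t$ has the form $\sum_\alpha\theta_\alpha(\tilde y)\,\partial\tilde y^\alpha$. The operator $y^\alpha_1$ is the partial derivative with respect to $\partial\tilde y^\alpha$, and $H_{y^\alpha}$ is the partial derivative with respect to $\tilde y^\alpha$. By \eqref{modes}, $\theta_\alpha=Ey^\alpha=\theta(H_{y^\alpha})$. So the image of $t$ is the Liouville form. The arc $\gamma$ lies in the leaf, and the lemma follows.
\end{proof}

We will use the fact that, in characteristic zero, a prime minimal over an ideal is stable under every derivation which preserves that ideal.

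\begin{lem}\label{pole}
Let $\varphi:\G\to\C((x))$ be a homomorphism of differential algebras with $\varphi(\G_0)\subset\C[[x]]$. Then $\varphi(t)\in\C[[x]]$.
\end{lem}
\begin{proof}
Suppose that $\varphi(t)$ has a pole of order $\ell\ge2$. The left side of \eqref{rel} then has a pole of order $N\ell$. Each term on the right has a pole of order at most $i\ell+N-i<N\ell$. This is impossible, so $\ell\le1$.

Taking the coefficient of $x^{-p}$ on $\G_p$ now defines an algebra homomorphism $\G\to\C$. It sends $t$ to the residue of $\varphi(t)$. It kills the ideal $\mathfrak d$ generated by the elements $\partial^jf$ and $\partial^jt-(-1)^jj!\,t$, where $f\in\G_0$ and $j\ge1$. So it is enough to show that $t$ is nilpotent modulo $\mathfrak d$.

The ring $\G/\mathfrak d$ is generated over $\G_0$ by $t$, and $t$ is integral over $\G_0$ by \eqref{rel}. The derivations $a_0$ preserve $\mathfrak d$, and they kill $t$ modulo $\mathfrak d$ by \eqref{modes}. The derivation $\Theta$ which equals $L(0)-p$ on $\G_p$ also preserves $\mathfrak d$. It restricts to $E$ on $\G_0$, and $\Theta t=t$.

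Let $K$ be the residue field of a minimal prime of $\G/\mathfrak d$. It is algebraic over the function field $K_0$ of a subvariety of $X$. By \eqref{E}, on $K_0$ the derivation $\Theta$ is a $K_0$-linear combination of the $a_0$. Derivations extend uniquely to algebraic extensions, so the same identity holds on $K$. Hence $t=\Theta t=0$ in $K$.
\end{proof}

\begin{cor}\label{extend}
Let $\Phi$ be a holomorphic map from a connected complex manifold to $Z$. Assume that $\Phi^{-1}(Z^\circ)$ is nonempty and that $\Phi$ is tangent to $\F$ there. Then $\Phi^*\theta$ and $\Phi^*\Omega$ extend holomorphically to the whole manifold.
\end{cor}
\begin{proof}
The form $\Phi^*\theta$ is meromorphic. If it had a pole, so would its restriction to a general arc crossing the polar divisor. By Lemma \ref{leaf}, that arc gives a homomorphism which contradicts Lemma \ref{pole}. For $\Omega$ use \eqref{liouville}.
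\end{proof}

The next lemma is a converse of Lemma \ref{leaf}.

\begin{lem}\label{tangent}
Let $\varphi$ be a differential homomorphism from $\G$ to a reduced differential algebra, which kills the ideal of $Z$. If $f_j,g_j\in R$ and $\sum_jg_jH_{f_j}$ vanishes on $Z$, then $\varphi\bigl(\sum_jg_j\partial f_j\bigr)=0$.
\end{lem}

The $1$-forms $\sum_jg_j\,df_j$ of this kind span the conormal spaces of $\F$ on $Z^\circ$. So an arc in $Z$ which extends to a differential homomorphism on $\G$ is tangent to $\F$.

\begin{proof}
Put $\zeta=\sum_jg_j\partial f_j$. Let $\mathfrak q$ be a prime of $\G$ minimal over the differential ideal generated by the ideal of $Z$. We must show that $\zeta\in\mathfrak q$. The derivations $\partial$ and $a_k$ act on the residue field $K$ of $\mathfrak q$. For $a\in V$ and $h\in K$ put
$$D_{a,h}=\sum_{k\ge0}\frac{\partial^kh}{k!}\,a_k .$$
This derivation of $K$ commutes with $\partial$. By \eqref{modes}, $D_{a,h}f=h\{a,f\}$ for $f\in\G_0$, and $D_{a,h}t=\partial(h\,Ea)-h\,\partial a$.

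By \eqref{E}, the function $\sum_jg_jEf_j$ vanishes on $Z$. Hence $\sum_jD_{f_j,hg_j}$ kills the differential subfield $K_0$ generated by $\G_0$, and it sends $t$ to $-h\zeta$.

Suppose that $\zeta\ne0$ in $K$. Then every $u\in K$ is the image of $t$ under a $K_0$-linear derivation commuting with $\partial$. By \eqref{rel}, some nonzero polynomial $P\in K_0[t_0,t_1,\dots]$ vanishes at $(t,\partial t,\dots)$. Choose $P$ of least degree. Applying our derivations gives
$$\sum_k\frac{\partial P}{\partial t_k}(t,\partial t,\dots)\,\partial^ku=0\qquad\text{for all }u\in K.$$
Since $\zeta\neq0$, the derivation $\partial$ is nonzero on $K$, so its powers are linearly independent over $K$. Therefore all partial derivatives of $P$ vanish at $(t,\partial t,\dots)$. This contradicts the choice of $P$.
\end{proof}

\subsection{Proof of the Technical Lemma}\label{subsec:tl}
Put $S_M=G^{1,M}+G^{M+1}$. Then $G^M/S_M=(\G/\J)_M$ is a cyclic $R$-module generated by $t^M$. Its annihilator $I_M$ increases with $M$. Let $I=\bigcup_MI_M$. Since $a_0t\in\J$, this is a Poisson ideal. We have to show that $I=R$.

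Suppose not. Let $Z$ be an irreducible component of the zero set of $I$. Choose $r\in Z^\circ$ lying on no other component, and use the notation of subsection \ref{subsec:darboux} at $r$. Let $\mathfrak p\subset\widehat R$ be the ideal of $Z$. A power of $\mathfrak p$ lies in $I\widehat R$.

\paragraph{Step 1: a grading of $W$.}
Let $b^1,\dots,b^l\in W$ lift generators of $\mathfrak m_W$. Let $T\in W$ be congruent to $\omega$ modulo $\widehat F^1$. One such choice is $T=c(\omega)$, because $y^\alpha_0\omega\in\widehat F^1$. Give the $b^i$ degree $(0,0)$ and $T$ degree $(0,1)$. We claim:
\begin{equation}\label{span}
W^{k,p}\text{ consists of the convergent sums of monomials in }b^i,T\text{ of degree}\ge(k,p).
\end{equation}
Indeed, modulo $\widehat F^1$ each $a^i$ is a power series in the $y^\alpha$ and the $b^j$, and $\omega$ equals $T$. So an element of $\widehat G^{k,p}$ is congruent, modulo $\widehat G^{k+1,p}$, to a convergent sum of monomials in $y^\alpha,b^j,T$ of degree $\ge(k,p)$. Iterate this and apply $c$.

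Put $D=c\circ L(0)$ on $W$. The map $c$ commutes with $\partial$ and with the modes of $W$. Together with skew-symmetry this gives
$$D(w_kw')=(Dw)_kw'+w_kDw'-(k+1)\,w_kw',\qquad [D,\partial]=\partial .$$
The operator $D$ preserves each $W^{k,p}$. It also preserves $W\cap\widehat N^1$. Indeed, for $w$ in this space \eqref{E} gives $r(Dw)=r(L(0)w)=r(h_0w)$ for some $h\in V$, and this is zero because $\mathfrak m_W[[\tilde y]]$ is a Poisson ideal.

Hence $D$ preserves the closed span of the monomials in elements of $W\cap\widehat N^1$ which have degree $\ge j$ in the sense of subsection \ref{subsec:darboux}. By \eqref{span} these subspaces have finite codimension, and they tend to zero. So $W$ is the direct product of the generalized eigenspaces of $D$. We call the real part of the eigenvalue the \emph{weight}. It may be zero or negative.

Since $D\overline\omega=2\overline\omega$, we can choose $T$ of weight $2$. We also choose each $b^i$ homogeneous. Call $b^i$ \emph{positive} if its weight is positive.

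The rank is constant on $Z$ near $r$. So \eqref{E} shows that, modulo $\mathfrak p$, the field $E$ is a combination of the $H_{y^\alpha}$. These kill $R_W$, and $c$ preserves $\mathfrak p$. Thus $DR_W\subset\mathfrak p$, and every positive $b$ lies in $\mathfrak p$. A power of $b$ then lies in $I\widehat R$. Applying $c$, we find $M,N$ such that
\begin{equation}\label{start}
T^Mb^N\in W^{1,M}+W^{0,M+1}\qquad\text{for every positive }b .
\end{equation}
Here and below, products are iterated $(-1)$-st products. The bracketing does not affect our statements.

\paragraph{Step 2: counting letters.}
Consider a monomial in the $b^i$ and $T$, of degree $(k,p)$. Let $w$ be the sum of the weights of the $b^i$ occurring in it, with derivatives not counted. The monomial has weight $2p+(w-k)$. We call $w-k$ its \emph{excess}.

By \eqref{mult}, the two algebras
$$\mathcal B=\bigoplus_{k,p\ge0}W^{k,p}/W^{k,p+1},\qquad \mathcal C=\bigoplus_{k,p\ge0}W^{k,p}/(W^{k+1,p}+W^{k,p+1})$$
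are commutative, with a derivation $\partial$. The part of $\mathcal B$ with $k=0$ is $\G_W$. We denote the class of $T$ by $t$ in both algebras.

\smallskip
\emph{Claim. Let $h$ be an element of $\mathcal B$ or $\mathcal C$ such that $hb$ is nilpotent for every positive $b$. Then there are $C\ge1$ and $N$ such that $h^N$ annihilates every monomial with $w\ge\max(k,C)$.}
\smallskip

The nilradical is stable under $\partial$, and $(h\,\partial b)^2=h\,\partial b\,\partial(hb)-hb\,\partial h\,\partial b$. By induction, every $h\,\partial^jb$ with $b$ positive is nilpotent. Let $\Lambda\ge1$ bound the weights of the $b^i$ from above. Choose $N$ such that $(h\,\partial^jb)^N=0$ for all positive $b$ and all $j<2\Lambda$.

A monomial with $w\ge k$ has at least $w/\Lambda$ letters $\partial^jb$ with $b$ positive. At most $w/(2\Lambda)$ of them have $j\ge2\Lambda$. The others come from a fixed finite set. If $w$ is large, one of them occurs $N$ times. This proves the Claim.

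\paragraph{Step 3: an element which makes the positive generators nilpotent.}
We show that there is $g\in t^M+\J_W$, of degree $M$ and weight $2M$ for some $M$, such that $gb$ is nilpotent in $\G_W$ for every positive $b$.

By \eqref{start}, the Claim applies to $h=t$ in $\mathcal C$. Let $C,N$ be the resulting constants, and let $\mu$ be a monomial of excess at least $C$. By \eqref{span} and homogeneity, $t^N\mu$ is, in $\G_W$, a convergent sum of monomials with the same excess and more derivatives. Iterating, we see that $t^{Nj}\mu$ is a convergent sum of monomials of the same excess with at least $j$ derivatives.

Only finitely many letters have positive excess. Call them \emph{large}. Let $\mathcal I\subset\G_W$ be the ideal generated by those monomials in the large letters whose excess is at least $C$. It is generated by finitely many of these monomials.

A monomial of excess at least $C$ with sufficiently many derivatives lies in $\J_W\mathcal I$. To see this, note that the product of its large letters has excess at least $C$. If some other letter carries a derivative, we are done. Otherwise many large letters carry a derivative. One of them can then be removed so that the remaining large letters still have excess at least $C$.

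Each graded piece of $\J_W\mathcal I$ is a finitely generated module over a complete local ring, so it is closed. We conclude that $t^{N_1}\mathcal I\subset\J_W\mathcal I$ for some $N_1$. The determinant trick gives $g\in t^M+\J_W$ with $g\mathcal I=0$. The generators of $\mathcal I$ are homogeneous, so we may replace $g$ by its component of degree $M$ and weight $2M$. Finally, $\mathcal I$ contains a power of each positive $b$.

\paragraph{Step 4: a power of $t$ lies in $\J_W$.}
Apply the Claim to $h=g$ in $\mathcal B$, and let $C,N$ now denote the new constants. Lift $g^N$ to an element $\Gamma\in W^{0,NM}$ of weight $2NM$.

Let $v\in W^{C,p}$ have weight $2q$, where $q\ge p$, and expand it by \eqref{span}. Its monomials of degree $(k,p)$ have $k\ge C$ and excess $2(q-p)\ge0$. So the Claim applies to them, and
$$\Gamma v\in W^{C,\,p+NM+1}.$$
The weight of $\Gamma v$ is $2(q+NM)$. Thus multiplication by $\Gamma$ lowers $q-p$ by one.

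Since $\overline\omega$ is nilpotent, $T^{N_0}\in W^{1,1}$ for some $N_0$. Hence $v=(T^{N_0})^C$ lies in $W^{C,C}$. It has weight $2q$ with $q=N_0C$, and its class in $\G_W$ is $t^q$. Multiply $v$ by $\Gamma$ exactly $s=q-C+1$ times. The result lies in $W^{0,M'+1}$, where $M'=q+sNM$. But its class in degree $M'$ is $g^{Ns}t^q$. So $g^{Ns}t^q=0$, and therefore $t^{M'}\in\J_W$.

\paragraph{Step 5: return to $V$.}
Step 4 says that $\omega^{M'}\in S_{M'}+N^j$ for every $j$.

The operators $x^i_{-1}$ generate a Lie algebra $\mathfrak n$ of endomorphisms of $V/F^{M'+1}$. Each commutator raises Li's filtration, so $\mathfrak n$ is nilpotent and finite-dimensional. The space $V/S_{M'}$ is a finitely generated $U(\mathfrak n)$-module, since each $F^k/F^{k+1}$ is a finitely generated $R$-module. It contains $G^{M'}/S_{M'}\simeq R/I_{M'}$ as a submodule.

Let $\mathfrak a$ be the augmentation ideal of $U(\mathfrak n)$. Order the monomials so that the letters without derivatives come first. This shows that $N^j\subset\mathfrak a^iV+S_{M'}$ if $j$ is large relative to $i$. The ideal $\mathfrak a$ has the Artin--Rees property \cite[Section 4.2]{MR}: for a submodule $\mathcal M'$ of a finitely generated module $\mathcal M$, we have $\mathfrak a^i\mathcal M\cap\mathcal M'\subset\mathfrak a\mathcal M'$ for large $i$.

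Hence the generator of $R/I_{M'}$ lies in $\mathfrak a\cdot R/I_{M'}$. This means that $I_{M'}$ does not vanish at $r$, which is a contradiction. \qed

\section{Polynomial curves in $X_V$}

In this section $V$ satisfies the assumptions of Theorem \ref{geom}. Let $\mathcal Q$ be the variety of polynomial maps $\gamma=(\gamma_1,\dots,\gamma_m):\C\to X$ with $\deg\gamma_i\le2\Delta_i$. For $\gamma\in\mathcal Q$, the map
$$s\mapsto s\cdot\gamma(1/s)$$
is again polynomial. Its value $\gamma^\infty\in X$ at $s=0$ is the vector of the coefficients of $u^{2\Delta_i}$ in the $\gamma_i(u)$.

\subsection{A lower bound}

\begin{prop}\label{lower}
Let $p\in X$, and let $Y\subset X$ be an irreducible closed cone. There is a subvariety of $\mathcal Q$, of dimension at least $\dim Y$, whose members satisfy:
\begin{enumerate}
\item $\gamma(0)=p$ and $\gamma^\infty\in Y$;
\item the map $f\mapsto f\circ\gamma$ extends to a differential homomorphism $\G\to\C[u]$, where $\partial$ acts on $\C[u]$ as $-u^2\frac{d}{du}$.
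\end{enumerate}
\end{prop}
\begin{proof}
For $v\in G^k$, give the operator $v_{n-1}$ degree $n-k$. Let $M_d\subset V^*$ be the span of the functionals obtained by composing $p$ with products of such operators, of total degree at most $d$. By \eqref{mult} and $p(G^1)=0$, the space $M_d$ kills $G^{d+1}$. In particular $M_{-1}=0$.

By \eqref{mult} and the commutator formula, the degree of a commutator is less than the sum of the degrees. So composition on the right induces commuting operators $v\langle n\rangle$ on $\gr M$, for $v\in\G_k$. They generate a commutative graded algebra $\mathcal O$, and $\gr M=\mathcal O\,p$. Operators of negative degree kill $p$, so they vanish. For the same reason $f\langle0\rangle=f(p)$ for $f\in\G_0$, and $t\langle1\rangle=0$ because $p\circ\partial=0$.

Consider the map
$$\G\to\mathcal O[[u]],\qquad v\mapsto\sum_nv\langle n\rangle u^n .$$
The formula $(\partial v)_{n-1}=-(n-1)v_{n-2}$ shows that it carries $\partial$ to $-u^2\frac d{du}$. The formula for the modes of $v_{-1}w$ shows that it is multiplicative. That formula is a finite sum on each $M_d$, since $M_d$ kills $G^{d+1}$. Hence $\mathcal O$ is generated by the elements $a^i\langle n\rangle$, $n\ge1$, and $t\langle n\rangle$, $n\ge2$. All of them have positive degree.

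We now use self-duality. Let $\widetilde I\subset V$ be the preimage of the ideal of $Y$, and let $U=\widetilde I^\perp$. Then $U^*=\prod_\Delta\C[Y]_\Delta$ is the completion of $\C[Y]$ at the origin. Since $U\perp C_2(V)$, formula \eqref{inv} and induction on $\Delta$ give
$$a_nU=0\quad(n\ge2\Delta),\qquad (a_{-1}v,v')=e^{\pi i\Delta}(v,a_{2\Delta-1}v')$$
for $a\in V_\Delta$, $v\in V$ and $v'\in U$. So $a_{2\Delta-1}$ preserves $U$. Its transpose is multiplication by $\overline a$ on $U^*$, up to a nonzero scalar.

Let $\mathcal E_d\subset U^*$ be the restriction of $M_d$. The restriction of $p$ has constant term $p(\one)=1$, so it is a unit in $U^*$. The space $\mathcal E_d$ contains its products with all elements of $\C[Y]$ of weight at most $d/2$. Therefore $\dim\mathcal E_d$ grows at least as fast as $d^{\dim Y}$.

Let $\mathcal O_Y$ be the quotient of $\mathcal O$ by the following elements: the $a^i\langle n\rangle$ with $n>2\Delta_i$, the $t\langle n\rangle$ with $n>4$, and the $a\langle2\Delta\rangle$ with $a\in\widetilde I\cap V_\Delta$. The corresponding modes kill $U$, so $\gr\mathcal E$ is a quotient of the graded vector space $\mathcal O_Y$. The algebra $\mathcal O_Y$ is finitely generated and positively graded. Hence its Krull dimension is at least $\dim Y$.

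A closed point of $\mathcal O_Y$ is determined by a curve $\gamma$ with properties 1 and 2, together with the image $\tau(u)\in u^2\C[u]$ of $t$. If $\gamma$ is constant, Lemma \ref{pole} with $x=1/u$ gives $\tau=0$. Since $\mathcal O_Y$ is positively graded, it follows that the map $(\gamma,\tau)\mapsto\gamma$ is finite. Its image is the required subvariety.
\end{proof}

\subsection{An upper bound}
Let $X_1$ be an irreducible component of $X$, of dimension $d>0$ and generic rank $2n$. It is a Poisson subvariety. Let $\mathcal Q_1\subset\mathcal Q$ consist of the curves in $X_1$ which start in $X_1^\circ$ and are tangent to $\F$.

\begin{prop}\label{upper}
Let $p$ be a general point of $X_1$.
\begin{enumerate}
\item The curves in $\mathcal Q_1$ with $\gamma(0)=p$ form a variety of dimension at most $2n$.
\item Suppose that $d=2n$, and fix a proper closed subset $Z\subset X_1$. Then those curves which also satisfy $\gamma^\infty\in Z$ form a variety of dimension at most $d-1$.
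\end{enumerate}
\end{prop}
\begin{proof}
Stratify $\mathcal Q_1$, or its subvariety defined by $\gamma^\infty\in Z$. It is enough to consider a smooth irreducible stratum $S$ on which the map $\gamma\mapsto\gamma(0)$ to $X_1^\circ$ is a submersion. Fix $\gamma_0\in S$. Let $S_0\subset S$ be the connected local submanifold through $\gamma_0$ formed by the curves which start on the local leaf through $\gamma_0(0)$. Then
$$\dim S_0=(\dim S-d)+2n .$$
We must show that $\dim S_0\le4n$ in part 1, and that $\dim S_0\le 4n-1$ in part 2.

Define maps $\Phi,\Psi:S_0\times\C\to X_1$ by
$$\Phi(\gamma,u)=\gamma(u),\qquad\Psi(\gamma,s)=s\cdot\gamma(1/s).$$
Near $u=0$, the map $\Phi$ takes values in a single leaf. By analytic continuation it is tangent to $\F$ wherever its value lies in $X_1^\circ$. The same holds for $\Psi$, because $E$ is tangent to $\F$. By Corollary \ref{extend}, the forms $\Phi^*\Omega$ and $\Psi^*\Omega$ are holomorphic.

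Let $\mathcal T$ be the tangent space of $S_0$ at $\gamma_0$. Its elements are polynomial vector fields $\xi(u)\in\C[u]^m$ along $\gamma_0$, tangent to $\F$. They span the tangent space of the leaf at $u=0$. So their $\C(u)$-span $\mathcal V$ has dimension $2n$.

For $\xi,\xi'\in\mathcal T$ put $\phi(u)=\Omega(\xi(u),\xi'(u))$. This function is entire, since $\Phi^*\Omega$ is holomorphic. By \eqref{liouville}, $s^2\phi(1/s)$ is the corresponding value of $\Psi^*\Omega$, so it is entire too. Thus $\phi$ is a polynomial of degree at most $2$. It follows that
\begin{equation}\label{vol}
\Omega^n(\xi_1(u),\dots,\xi_{2n}(u)),\qquad\xi_i\in\mathcal T,
\end{equation}
is a polynomial of degree at most $2n$.

Let $\mathcal L$ be the subsheaf of the constant sheaf $\mathcal V$ on $\mathbb P^1$ which is generated by $\mathcal T$. It is a globally generated vector bundle of rank $2n$. The form $\Omega^n$ embeds $\det\mathcal L$ into $\mathcal O_{\mathbb P^1}(2n)$. Therefore
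$$\dim\mathcal T\le h^0(\mathcal L)=2n+\deg\mathcal L\le4n .$$
This proves part 1.

In part 2, $S_0$ is open in $S$. Let $\pi:\widetilde X\to X_1$ be a resolution. By Corollary \ref{extend}, $\pi^*\Omega^n$ is regular. The map $\Psi$ lifts to a rational map $S\times\C\dashrightarrow\widetilde X$, which is defined at the general point of the divisor $S\times\{0\}$. This divisor is mapped into $\pi^{-1}(Z)$, which has dimension less than $2n$. So the $2n$-form $\Psi^*\Omega^n$ restricts to zero on it.

This says that the coefficient of $u^{2n}$ in \eqref{vol} vanishes. Hence $\deg\mathcal L\le2n-1$, and $\dim\mathcal T\le4n-1$.
\end{proof}

\subsection{Proof of Theorem \ref{geom}}
We may assume that $X\ne\{0\}$. Let $X_1$ be an irreducible component of least dimension $d$, with generic rank $2n$. Choose a general point $p\in X_1$. It lies on no other component, so every polynomial curve starting at $p$ lies in $X_1$. By Lemma \ref{tangent}, the curves given by Proposition \ref{lower} belong to $\mathcal Q_1$.

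Take $Y=X_1$. Propositions \ref{lower} and \ref{upper} give $d\le2n$. So $d=2n$, and $X_1^\circ$ is a symplectic leaf.

Suppose that $X_2$ is another component, and take $Y=X_2$. The curves now have $\gamma^\infty\in X_1\cap X_2$. Part 2 of Proposition \ref{upper} gives $\dim X_2\le d-1$, contrary to the choice of $X_1$. Thus $X=X_1$ is irreducible.

Let $\pi:\widetilde X\to X$ be a resolution. By Corollary \ref{extend}, $\theta$ and $\Omega$ are regular on $\widetilde X$. By Lemma \ref{leaf}, the relations of $\G$ hold for the jets of arcs in $\pi^{-1}(X^\circ)$. By continuity, \eqref{arc} defines a homomorphism for every holomorphic arc in $\widetilde X$.

Now let $Z\subset X$ be any irreducible closed Poisson subvariety. Near a general point of $Z$, the map $\pi^{-1}(Z)\to Z$ has a holomorphic section. So every arc in $Z$ near that point extends to a differential homomorphism on $\G$. By Lemma \ref{tangent}, every such arc is tangent to $\F$. Hence $Z^\circ$ is a single leaf. Its complement in $Z$ is a proper closed Poisson subset. By Noetherian induction, $X$ has finitely many leaves.

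The leaves have even dimension, so $X\setminus X^\circ$ has codimension at least $2$. Therefore $\Omega$ extends to a symplectic form on the smooth locus of the normalization. We have seen that it is regular on a resolution. \qed

\section{Consequences}

\subsection{Proof of Theorem \ref{main}}

\paragraph{$(3)\Rightarrow(1)$.} By Lemma \ref{shift}, $V$ satisfies the assumptions of Theorem \ref{geom} after a shift of the conformal vector. The Poisson variety $X_V$ does not depend on the conformal vector. This proves (1), together with the statements on irreducibility and on symplectic singularities.

\paragraph{$(1)\Rightarrow(4)$.} The algebra $B=\gr A(V)$ is a Poisson quotient of $R$. The symbols of central elements of $A(V)$ are killed by all $H_f$. So it suffices to show that such elements form a finite-dimensional subspace of $B$.

Associated primes of $B$ are Poisson ideals. If $\mathfrak q$ is a maximal one, its annihilator is a nonzero Poisson ideal, torsion-free over $B/\mathfrak q$. By Noetherian induction, $B$ has a finite filtration by Poisson ideals in which each quotient is a finitely generated torsion-free module over $\C[\overline L]$, for some leaf $L$.

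In such a quotient, take a shortest $\C(L)$-linear relation between elements killed by all $H_f$, with one coefficient equal to $1$. Applying the $H_f$ shows that all the coefficients are constant. So the dimension of the space of these elements is at most the rank of the quotient.

\paragraph{$(4)\Rightarrow(3)\Rightarrow(2)$.} The element $[\omega]$ is central, and it acts on the top component of an irreducible admissible module by the lowest conformal weight.

\paragraph{$(2)\Rightarrow(3)$ and the last assertion.} Suppose that $[\omega]$ is not algebraic. Write $A(V)=A(V)[z]/(z-[\omega])$, and use the quotient filtration with $z$ in degree $0$. The associated graded algebra is a finitely generated commutative $\C[z]$-algebra. By generic freeness, there is a nonzero $f\in\C[z]$ such that $A(V)[1/f]$ is free over $\C[z,1/f]$. It is nonzero because $[\omega]$ is not algebraic.

Hence $A(V)/([\omega]-h)\ne0$ whenever $f(h)\ne0$. A simple module over this quotient is the top component of an irreducible admissible $V$-module of lowest weight $h$. \qed

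\subsection{Further properties of $A(V)$ and $\mathcal P(V)$}
Theorem \ref{main} makes the theory of quasi-lisse VOAs available as soon as one polynomial equation for $[\omega]$ is known.

\begin{cor}
Let $V$ be as in Theorem \ref{main}, and assume that $[\omega]$ is algebraic in $A(V)$.
\begin{enumerate}
\item $V$ has finitely many irreducible ordinary modules, and their characters satisfy a modular linear differential equation.
\item $A(V)$ has finitely many prime ideals.
\item The reduced algebras of $\mathcal P(V)$ and $\gr A(V)$ are isomorphic domains of even Krull dimension.
\end{enumerate}
\end{cor}
\begin{proof}
By Theorem \ref{main}, $V$ is quasi-lisse. Part 1 then follows from \cite[Sections 4 and 5]{AK}. I. Losev proved in the appendix to \cite{ES} that a filtered quantization of a Poisson algebra with finitely many leaves has finitely many prime ideals. This gives part 2. Part 3 follows from Theorem \ref{dgrz} and the fact that $X_V$ is the closure of one leaf.
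\end{proof}

In the opposite direction, the $C_2$--algebra can force a continuous spectrum of conformal weights.

\begin{cor}
Let $V$ be as in Theorem \ref{main}. Suppose that $X_V$ is reducible, or that it has a closed Poisson subvariety of odd dimension. Then all but finitely many complex numbers are lowest conformal weights of irreducible admissible $V$-modules.
\end{cor}
\begin{proof}
Otherwise $X_V$ would be irreducible with finitely many leaves. Every closed Poisson subvariety would then be a finite union of leaves, and so it would have even dimension.
\end{proof}

\end{document}
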